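\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\B{{\bf B}}
\def\G{\mathcal{G}}
\def\P{\mathcal{P}}

\title{Acceleration without convexity: Euler fields, equipartition, and convergence of Nesterov's method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nesterov's accelerated method minimizes a Taylor-like model of the objective based at an extrapolated point. Its momentum coefficient tends to one, which defeats the usual {\L}ojasiewicz argument for nonconvex problems. We prove that on any real-analytic function, and on any sufficiently smooth semialgebraic one, bounded iterates of the unmodified method have finite length and converge to a stationary point $x^*$, provided the step-sizes tend to zero. This proviso is automatic for small learning rates. Moreover, the function values are at most $f(x^*)+O(k^{-2-\delta})$ for some $\delta>0$. We use no convexity, growth condition, or restarts. The same conclusions hold in continuous time with damping $\alpha/t$ when $\alpha>2$, and for nonsmooth subanalytic functions when $\alpha>3$; neither threshold can be lowered. The main tool is a strengthening of the {\L}ojasiewicz inequality, which forces any inertial trajectory to hold a definite share of its energy in kinetic form.
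\end{abstract}

\section{Introduction}
Many algorithms minimize a function $f$ on $\R^n$ through a sequence of easy subproblems, each built from a Taylor-like model of $f$. The simplest model based at a point $y$ is the quadratic
$$f_y(x):=f(y)+\langle\nabla f(y),x-y\rangle+\frac{1}{2s}\|x-y\|^2,$$
where $s>0$ is the learning rate. Basing the model at the current iterate gives gradient descent. Basing it at an extrapolated point gives the accelerated method of Nesterov \cite{nest}:
\begin{equation}\label{eqn:nag}
y_k=x_k+\beta_k(x_k-x_{k-1}),\qquad x_{k+1}=y_k-s\nabla f(y_k).
\end{equation}
The momentum coefficients satisfy $k(1-\beta_k)\to\alpha$, and the classical choices have $\alpha=3$. The continuous counterpart, identified by Su-Boyd-Cand\`es \cite{sbc}, is
\begin{equation}\label{eqn:ode}
\ddot x+\frac{\alpha}{t}\dot x\in-\partial f(x).
\end{equation}

For convex functions that have minimizers, these schemes are well understood. The function values converge at the rate $O(k^{-2})$ when $\alpha\geq3$. When $\alpha>3$, the iterates converge and the rate is $o(k^{-2})$ \cite{cd,acpr,ap}. Convergence of the iterates for $\alpha=3$ was established only recently \cite{jr,bfn}. Faster rates are known when convexity is combined with growth conditions \cite{adr}.

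Without convexity, there is an equally satisfactory theory for methods that have no momentum. Drusvyatskiy-Ioffe-Lewis \cite{dil} show that if the step-sizes of an algorithm based on Taylor-like models tend to zero, then its limit points are stationary, and they relate the step-sizes to error bounds. For analytic and semialgebraic problems, the {\L}ojasiewicz inequality \cite{loj} upgrades such statements to convergence of the whole sequence \cite{ama,abs,bp}. The rates obtained are those of gradient descent, which on the function $x^q$ decreases the objective like $k^{-q/(q-2)}$. Thus no exponent larger than one is valid for all polynomials.

The paper \cite{dil} mentions inertial variants but does not analyze them. This leaves a natural question.
\begin{center}
Does Nesterov's method converge, and does it accelerate, when $f$ is analytic but not convex?
\end{center}
Existing nonconvex results change the method. They keep the momentum bounded away from one \cite{ipiano,laszlo,jll}, add a safeguarding gradient step \cite{lilin}, or alter the parameters so as to obtain stationarity estimates \cite{gl,dp}. In continuous time, vanishing damping was studied by Cabot-Engler-Gadat \cite{ceg}, and Haraux-Jendoubi \cite{hj} prove convergence when the damping decays slowly enough relative to the {\L}ojasiewicz exponent $\vartheta$. The obstacle at the damping $\alpha/t$ is easy to see. The standard argument yields the inequality $\dot W\leq-cW^{2\vartheta}/t$ for an energy $W$. When $\vartheta>1/2$ this gives only logarithmic decay, whereas finite length calls for decay faster than $t^{-2}$.

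We answer both parts of the question affirmatively. Theorem~\ref{thm:nag} considers bounded iterates of \eqref{eqn:nag} on a subanalytic $C^5$ function, with any $\alpha>3/2$ and the usual restriction $s\leq1/L$. If the step-sizes $\|x_{k+1}-x_k\|$ tend to zero, or merely if $s$ is small, then the iterates have finite length, their limit $x^*$ is stationary, and
$$f(x_k)\leq f(x^*)+O(k^{-2-\delta})\qquad\textrm{for some }\delta>0.$$
Theorem~\ref{thm:ode} proves the same for \eqref{eqn:ode}, including nonsmooth $f$. To our knowledge, even convergence of the iterates was previously open for nonconvex polynomials.

The proof replaces convexity by geometry. Friction removes only kinetic energy, so we must show that kinetic energy is a definite share of the total. For a convex function this follows from the classical virial identity, applied to the vector field $x-x^*$. For a general subanalytic function, Theorem~\ref{thm:euler} constructs a substitute: a field $\xi$ that obeys an Euler identity for $f$, and that dilates space at a known rate in every direction in which $f$ varies appreciably. Momentum is nearly conserved in the remaining directions. A multiscale summation then gives equipartition of energy with the sharp constant (Corollary~\ref{cor:equi}), which is what allows the classical value $\alpha=3$.

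The field is built on finite sets by resolution of singularities, and made global by the finiteness principle of Fefferman-Shvartsman \cite{fs}. The convex sets in this construction, and their refinement by Helly's theorem, are modeled on Fefferman's work on Whitney's extension problem \cite{feff}. Lipschitz vector fields adapted to singular sets are familiar from Lipschitz stratifications \cite{par}, and stratifications have recently been used to prove convergence of the subgradient method \cite{cs}. In discrete time we also use the gradient-dependent damping of Nesterov's method observed in \cite{sdjs}.

Our estimates are asymptotic, and the exponent $\delta$ and the constants are not explicit. We assume that the iterates are bounded. The limit need not be a local minimizer, which is why the bound on function values is one-sided.

Section~\ref{sec:notation} records the tools we need. Section~\ref{sec:main} constructs the field and proves equipartition. Section~\ref{sec:ode} applies these results to \eqref{eqn:ode}, and Section~\ref{sec:nag} treats the algorithm \eqref{eqn:nag}.

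\section{Notation}\label{sec:notation}
We write $\B$ for the closed Euclidean unit ball and $\|\cdot\|_2$ for the $L^2$ norm of a function of time. For a scalar or vector $z$, set
$$\Phi(z):=z\log(1/\|z\|),\qquad\Phi(0):=0.$$
We will use the elementary inequality $\rho\log(r/\rho)\leq r$ for $0<\rho\leq r$.

The symbol $\partial f$ denotes the Clarke subdifferential of a locally Lipschitz function $f$, and a point $x$ is {\em stationary} if $0\in\partial f(x)$. We work with subanalytic functions \cite{bm}, a class containing all real-analytic and all semialgebraic functions. If $f$ is locally Lipschitz and subanalytic, then the graph of $\partial f$ over a closed ball is compact and subanalytic. Moreover, along any absolutely continuous curve $x(\cdot)$, the chain rule
\begin{equation}\label{eqn:chain}
\tfrac{d}{dt}f(x(t))=\langle g,\dot x(t)\rangle\qquad\textrm{for all }g\in\partial f(x(t))
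\end{equation}
holds for almost every $t$; see \cite{bdls} and \cite[Theorem 5.8]{ddkl}.

Our first tool is Hironaka's theorem. The form below follows from \cite[Theorem 0.1 and Corollary 4.9]{bm}: uniformize $X$, give the product of the nonzero functions normal crossings, and take finitely many charts.

\begin{theorem}[Monomialization]\label{thm:mono}
Let $X\subset\R^m$ be compact and subanalytic, and let $\psi_1,\ldots,\psi_q$ be analytic functions on $\R^m$. Then $X$ is a finite union of sets $\pi(Q)$, where $Q$ is a cube $[-\frac12,\frac12]^d$ and $\pi$ is an analytic map from a neighborhood of $Q$ into $X$, such that each function $\psi_i\circ\pi$ is either zero or a monomial times an analytic function with no zeros in $Q$.
\end{theorem}

Our second tool is proved in \cite{fs}.

\begin{theorem}[Finiteness principle]\label{thm:fs}
There is a constant $\kappa\geq1$, depending only on $n$, with the following property. Let $F$ assign a nonempty compact convex subset of $\R^n$ to each point of a pseudometric space. If the restriction of $F$ to every set of at most $2^n$ points has a $\lambda$-Lipschitz selection, then $F$ has a $\kappa\lambda$-Lipschitz selection.
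\end{theorem}

We also use two classical facts. By Helly's theorem, a family of compact convex sets in $\R^d$ has a common point if every $d+1$ of them do. By John's theorem, every symmetric compact convex set $\sigma\subset\R^n$ satisfies $\mathcal E\subset\sigma\subset\sqrt n\,\mathcal E$ for some centered, possibly degenerate, ellipsoid $\mathcal E$.

\section{Main results}\label{sec:main}
Throughout this section, $f\colon\R^n\to\R$ is locally Lipschitz and subanalytic, $U$ is a closed ball, and
$$\G:=\{(x,g):x\in U,~g\in\partial f(x)\}.$$
The results concern the level zero of $f$, and will later be applied to $f$ minus a constant. The letter $C$ denotes constants that depend only on $f$ and $U$.

\subsection{Logarithmic Euler fields}
A monomial $\psi$ satisfies the identity $\sum_l\Phi(u_l)\,\partial_l\psi(u)=\Phi(\psi(u))$, whatever its degree. Monomialization transfers this identity to any finite configuration of points.

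\begin{lemma}[Finite configurations]\label{lem:finite}
For each integer $N$ there is a constant $C_N\geq1$ with the following property. Given $\tau\geq0$ and pairs $(x_1,g_1),\ldots,(x_N,g_N)\in\G$, there exist vectors $\xi_1,\ldots,\xi_N$ satisfying, for all $i$ and $j$,
\begin{equation}\label{eqn:finite}
\begin{aligned}
|\langle g_i,\xi_i\rangle-\Phi(f(x_i))|&\leq C_N(1+\tau)|f(x_i)|,\\
\|\xi_i-\xi_j-\Phi(x_i-x_j)\|&\leq C_N(1+\tau)\|x_i-x_j\|,\\
\|\xi_i\|&\leq C_Ne^{-\tau/2}.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:mono} to the set of all lists $(x_i,g_i,f(x_i))_{i\leq N}$ with $(x_i,g_i)\in\G$. As the functions $\psi$, take the entries $f(x_i)$ and the coordinates of the differences $x_i-x_j$. The given list equals $\pi(u)$ for one of finitely many maps $\pi$ and some $u\in Q$. Regard its entries as analytic functions of $u$. The chain rule \eqref{eqn:chain} along line segments, together with continuity, gives $d(f(x_i))=\langle g_i,dx_i\rangle$.

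Define a vector $\zeta$ by $\zeta_l:=\Phi(u_l)$ if $|u_l|\leq e^{-\tau}$, and $\zeta_l:=0$ otherwise. Since $|\Phi(u_l)|\leq|u_l|^{1/2}$, the vectors $\xi_i:=dx_i(u)\zeta$ satisfy the third inequality. We claim that each of the chosen functions satisfies
\begin{equation}\label{eqn:logder}
d\psi(u)\zeta=\Phi(\psi(u))+O\big((1+\tau)|\psi(u)|\big).
\end{equation}
We may suppose $\psi(u)=u^\nu\rho(u)$, where $\rho$ has no zeros in $Q$. If $\psi(u)=0$, then $u$ lies on a coordinate hyperplane on which $\psi$ vanishes. The vector $\zeta$ is tangent to this hyperplane, so both sides are zero. Otherwise, we have
$$\frac{d\psi(u)\zeta}{\psi(u)}=\sum_{l:\;\nu_l>0,\;|u_l|\leq e^{-\tau}}\nu_l\log\frac1{|u_l|}+O(1)=\log\frac1{|\psi(u)|}+O(1+\tau),$$
because every omitted logarithm is at most $\tau$. This proves \eqref{eqn:logder}.

Taking $\psi=f(x_i)$ gives the first inequality. For the second, apply \eqref{eqn:logder} to each coordinate $z_l$ of $z=x_i-x_j$, and note the bound $|\Phi(z_l)-z_l\log(1/\|z\|)|\leq\|z\|$.
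\end{proof}

To pass from finite sets to all of $U$, we set aside the directions in which $f$ hardly varies.

\begin{definition}[Neutral fields]
A map $Z\colon U\to\B$ is {\em neutral} if it is $1$-Lipschitz and satisfies $|\langle g,Z(x)\rangle|\leq|f(x)|$ for all $(x,g)\in\G$. We write $\sigma(x)$ for the set of values at $x$ of all neutral fields.
\end{definition}

Each set $\sigma(x)$ is symmetric, convex, and compact, and we have
\begin{equation}\label{eqn:siglip}
\sigma(y)\subset\sigma(x)+\|x-y\|\B\qquad\textrm{for all }x,y\in U.
\end{equation}
For example, if $f$ is the square of the first coordinate in the plane, then $\sigma(x)$ is comparable to a rectangle with sides $\sqrt{f(x)}$ and $1$.

\begin{theorem}[Logarithmic Euler field]\label{thm:euler}
There is a map $\xi\colon U\to\R^n$ such that the following hold for all $x,y\in U$ and $r\in(0,1]$ with $\|x-y\|\leq r$, all $g\in\partial f(x)$, and all $\tau\geq0$.
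\begin{enumerate}
\item {\bf(Euler identity)} $\quad|\langle g,\xi(x)\rangle-\Phi(f(x))|\leq C|f(x)|$,
\item {\bf(continuity)} $\quad\|\xi(x)-\xi(y)\|\leq Cr\log(e/r)$,
\item {\bf(dilation)} $\quad\xi(x)-\xi(y)-\log(1/r)\,(x-y)\in C(\sigma(x)+r\B)$,
\item {\bf(size)} $\quad\xi(x)\in C(1+\tau)\sigma(x)+Ce^{-\tau/2}\B$.
\end{enumerate}
\end{theorem}
\begin{proof}
Set $N:=2^n$, and let $C_0$ be the constant of Lemma~\ref{lem:finite} for $N(nN+2)$ points. Denote the components of an element $i\in\G$ by $(x_i,g_i)$. For a finite set $S\subset\G$, let $K_\tau(S)$ consist of the families $(\xi_i)_{i\in S}$ that satisfy \eqref{eqn:finite} with the constant $C_0$. This set is compact and convex, and it is nonempty when $|S|\leq N(nN+2)$. Define the compact convex sets
$$\Gamma_\tau(i):=\bigcap_{|S|\leq N}\big\{\xi_i:\xi\in K_\tau(S\cup\{i\})\big\}.$$
We establish two properties of these sets.

(a) {\em If $S_0\subset\G$ has at most $N$ elements, then some family $\xi\in K_\tau(S_0)$ satisfies $\xi_i\in\Gamma_\tau(i)$ for all $i\in S_0$.} Indeed, for each $S$ with $|S|\leq N$, consider the restrictions to $S_0$ of the families in $K_\tau(S_0\cup S)$. They form a compact convex set in a space of dimension at most $nN$. Any $nN+1$ of these sets intersect, by the choice of $C_0$. Helly's theorem provides a common point, which is the required family.

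(b) {\em The inclusion $\Gamma_0(i)-\Gamma_\tau(i)\subset C(1+\tau)\sigma(x_i)$ holds.} To see this, take $z\in\Gamma_0(i)$ and $z'\in\Gamma_\tau(i)$, and set $\lambda:=2C_0(1+\tau)$. Define
$$F(i):=\{(z-z')/\lambda\},\qquad F(j):=\{v\in\B:|\langle g_j,v\rangle|\leq|f(x_j)|\}\quad\textrm{for }j\neq i.$$
Given $S$ with $|S|\leq N$, extend $z$ and $z'$ to families $\xi\in K_0(S\cup\{i\})$ and $\xi'\in K_\tau(S\cup\{i\})$. The terms involving $\Phi$ cancel in their difference. Hence $(\xi-\xi')/\lambda$ is a selection of $F$ on $S\cup\{i\}$ that is $1$-Lipschitz for the pseudometric $\|x_j-x_{j'}\|$, and its value at $i$ obeys the same bounds as its other values. Theorem~\ref{thm:fs} yields a $\kappa$-Lipschitz selection on $\G$. This selection depends only on the component $x_j$, and dividing it by $\kappa$ gives a neutral field. Claim (b) follows.

Now set $\omega(r):=r\log(e/r)$ for $0<r\leq1$, with $\omega(0):=0$ and $\omega(r):=1$ for $r\geq1$. This function is concave and nondecreasing, so $\omega(\|x_i-x_j\|)$ is a pseudometric on $\G$. By (a) and \eqref{eqn:finite}, the map $\Gamma_0$ has a $2C_0$-Lipschitz selection for this pseudometric on every set of at most $N$ points. Theorem~\ref{thm:fs} yields a global Lipschitz selection, which we may write as $\xi(x_i)$. The Euler identity and continuity follow at once. The size estimate follows by comparing $\xi(x_i)$ with any element of $\Gamma_\tau(i)$, using (b).

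Finally, choose $i,j\in\G$ with $x_i=x$ and $x_j=y$, and let $(z_i,z_j)$ be the family provided by (a) for $\tau=0$. By (b), we have $\xi(x)-z_i\in C\sigma(x)$ and $\xi(y)-z_j\in C\sigma(y)$. Moreover, $z_i-z_j$ lies within $C_0r$ of $\Phi(x-y)$, which lies within $r$ of $\log(1/r)(x-y)$. In view of \eqref{eqn:siglip}, the dilation property follows.
\end{proof}

\begin{remark}[The {\L}ojasiewicz inequality]
The Euler identity and the size estimate imply
$$Ce^{-\tau/2}\|g\|\geq|f(x)|\big(\log(1/|f(x)|)-C(2+\tau)\big).$$
Taking $\tau$ to be a small multiple of $\log(1/|f(x)|)$ recovers the inequality $\|g\|\geq c|f(x)|^\vartheta$ near the level zero, with $\vartheta<1$. The additional content of Theorem~\ref{thm:euler} is that it relates different points to one another.
\end{remark}

\subsection{Equipartition of energy}
The next definition covers both continuous and discrete time.

\begin{definition}[Trajectory]
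A {\em trajectory} on $[0,T]$ consists of a Lipschitz curve $y\colon[0,T]\to U$, a finite Borel measure $\mu$ on $(0,T]$, a Borel map $g$ satisfying $g(t)\in\partial f(y(t))$ for $\mu$-almost every $t$, and a {\em momentum}
$$p(t)=p(0)-\int_{(0,t]}g\,d\mu.$$
For an interval $I=[a,b]$, we set
$$A(I):=\int_a^b\big(\|p\|^2+\|\dot y\|^2\big)\,dt+\int_{(a,b]}|f(y)|\,d\mu,$$
and we abbreviate $A:=A([0,T])$.
\end{definition}

In our applications, $p$ will be close to $\dot y$, and $\mu$ will be close to Lebesgue measure or to counting measure.

\begin{theorem}[Virial inequality]\label{thm:virial}
Consider a trajectory whose curve has length at most one. Fix $r\in(0,1/e]$ and $\tau\geq0$, and set $\Lambda:=\log(1/r)$. Then the inequality
$$\int\Phi(f(y))\,d\mu\leq\Lambda\|p\|_2\|\dot y\|_2+C(\sqrt\Lambda+\tau)A+Cr\Lambda\int\|g\|\,d\mu+Ce^{-\tau/2}P$$
holds, where $P:=\|p(0)\|+\|p(T)\|+\sqrt{A/T}$.
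\end{theorem}
\begin{proof}
For an interval $J=[a,b]$, let $p_J$ and $\dot y_J$ be the means of $p$ and $\dot y$ over $J$, and put $\xi[J]:=\xi(y(b))-\xi(y(a))$. Let $r_0$ be the length of the curve, set $r_k:=2^{-k}r_0$, and let $K\geq0$ be the first index with $r_K\leq r$. Note that $K\leq3\Lambda$, and that $r_k>r/2$ for $1\leq k\leq K$.

Starting from $I_0:=[0,T]$, bisect repeatedly by arclength. This produces partitions $\P_0,\ldots,\P_K$ of $I_0$, in which each interval of $\P_k$ carries arclength $r_k$. For $J\in\P_k$ with $k\geq1$, let $J^+$ be its parent and set $d_J:=p_J-p_{J^+}$. Orthogonality of martingale differences gives
\begin{equation}\label{eqn:orth}
\sum_J|J|\,\|d_J\|^2\leq\|p\|_2^2,\qquad\sum_J|J|\,\|\dot y_J-\dot y_{J^+}\|^2\leq\|\dot y\|_2^2.
\end{equation}
Here and below, $\sum_J$ runs over $\P_1\cup\dots\cup\P_K$.

\smallskip\noindent{\em Step 1: decomposition.} Let $\eta$ be the piecewise affine function of time that interpolates $\xi(y(\cdot))$ at the nodes of $\P_K$. Continuity of $\xi$ gives $\|\eta-\xi(y)\|\leq Cr\Lambda$. The Euler identity therefore implies
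\begin{equation}\label{eqn:step1}
\int\Phi(f(y))\,d\mu\leq\int\langle g,\eta\rangle\,d\mu+Cr\Lambda\int\|g\|\,d\mu+CA.
\end{equation}
We have $\int\langle p,\dot\eta\rangle\,dt=\sum_{J\in\P_K}\langle p_J,\xi[J]\rangle$. Integrating by parts and telescoping over the partitions, we obtain
\begin{equation}\label{eqn:decomp}
\int\langle g,\eta\rangle\,d\mu=\langle p_{I_0}-p(T),\xi(y(T))\rangle-\langle p_{I_0}-p(0),\xi(y(0))\rangle+\sum_J\langle d_J,\xi[J]\rangle.
\end{equation}

\smallskip\noindent{\em Step 2: momentum is nearly conserved in neutral directions.} Consider intervals $J\subset I$ such that $J$ carries at least half the arclength of $I$. We claim
\begin{equation}\label{eqn:cons}
|\langle p_J-p(t),z\rangle|\leq2A(I)\qquad\textrm{for all }t\in I\textrm{ and }z\in\sigma(y(t)).
\end{equation}
Choose a neutral field $Z$ with $Z(y(t))=z$. By the product rule, the function $\langle p,Z(y)\rangle$ varies on $I$ by at most $A(I)$. Its mean over $J$ is thus within $A(I)$ of $\langle p(t),z\rangle$. Since $Z$ is $1$-Lipschitz, this mean differs from $\langle p_J,z\rangle$ by at most
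$$\frac2{|J|}\int_J\|\dot y\|\,dt\int_J\|p\|\,dt\leq A(J).$$
This proves \eqref{eqn:cons}.

By \eqref{eqn:cons} and the size estimate, the first two terms on the right of \eqref{eqn:decomp} contribute at most $C(1+\tau)A+Ce^{-\tau/2}P$. Applying \eqref{eqn:cons} to both $J$ and $J^+$ also gives
\begin{equation}\label{eqn:dJ}
|\langle d_J,z\rangle|\leq4A(J^+)\qquad\textrm{for all }t\in J^+\textrm{ and }z\in\sigma(y(t)).
\end{equation}

\smallskip\noindent{\em Step 3: the main term.} For $J\in\P_k$, define $e_J$ by the equation
$$\xi[J]=\log(1/r_k)\,|J|\,\dot y_J+e_J.$$
The vectors $|J|d_J$ sum to zero over the two children of any interval. Hence the first terms contribute
$$\sum_{k=1}^K\log(1/r_k)\sum_{J\in\P_k}|J|\,\langle d_J,\dot y_J-\dot y_{J^+}\rangle\leq(\Lambda+1)\|p\|_2\|\dot y\|_2$$
to the sum in \eqref{eqn:decomp}. Here we used \eqref{eqn:orth} and the bounds $0\leq\log(1/r_k)\leq\Lambda+1$.

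\smallskip\noindent{\em Step 4: the remainder.} Fix $J\in\P_k$ and $t\in J^+$. Continuity, dilation, and \eqref{eqn:siglip} give
$$\|e_J\|\leq C\Lambda r_k\qquad\textrm{and}\qquad e_J\in C\big(\sigma(y(t))+r_k\B\big).$$
Let $w_1,\ldots,w_n$ be orthonormal axes of a John ellipsoid of $\sigma(y(t))$, with semi-axis lengths $\ell_i(t)\geq0$. If $\ell_i(t)\leq r_k$, then $|\langle e_J,w_i\rangle|\leq Cr_k$. If $\ell_i(t)>r_k$, then
$$|\langle e_J,w_i\rangle|\leq C\min\{\ell_i(t),\Lambda r_k\}\qquad\textrm{and}\qquad|\langle d_J,w_i\rangle|\leq4A(J^+)/\ell_i(t),$$
the latter by \eqref{eqn:dJ}. Consequently we have
\begin{equation}\label{eqn:rem}
|\langle d_J,e_J\rangle|\leq Cr_k\|d_J\|+CA(J^+)\inf_{t\in J^+}N_k(t),
\end{equation}
where
$$N_k(t):=\sum_{i:\;\ell_i(t)>r_k}\min\Big\{1,\frac{\Lambda r_k}{\ell_i(t)}\Big\}.$$

Since $r_k^2\leq|J|\int_J\|\dot y\|^2dt$, the Cauchy-Schwarz inequality and \eqref{eqn:orth} bound the sum of the first terms in \eqref{eqn:rem} by $C\sqrt K\|p\|_2\|\dot y\|_2\leq C\sqrt\Lambda A$. For the second terms, observe that $\sum_kN_k(t)\leq n(3+\log_2\Lambda)$ for every $t$, because $r_k$ decreases geometrically. Write each $A(J^+)$ as a sum over the intervals of $\P_K$ that it contains, and choose one time $t$ in each of those intervals. The second terms then sum to at most $C(1+\log\Lambda)A$. Combining these bounds with \eqref{eqn:step1} and \eqref{eqn:decomp} completes the proof.
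\end{proof}

At a small energy level $E$, the logarithms dominate all the constants. This yields the following clean statement.

\begin{corollary}[Equipartition]\label{cor:equi}
Fix $w\in(0,1]$, $M\geq1$, and $\epsilon>0$. For every sufficiently small $\theta>0$, the following holds once $E>0$ is small enough. Suppose that a trajectory satisfies
\begin{itemize}
\item {\bf(duration)} $\quad M^{-1}E^{\theta-1/2}\leq T\leq ME^{\theta-1/2}$ and $\mu((0,T])\leq MT$,
\item {\bf(energy)} $\quad A\leq MET$, and $f(y)\leq ME$ holds $\mu$-almost everywhere,
\item {\bf(force)} $\quad\int\|g\|\,d\mu\leq ME^{1-w}T$,
\item {\bf(endpoints)} $\quad\|p(0)\|,\|p(T)\|\leq M\sqrt E$.
\end{itemize}
Then the inequality
$$\int f(y)\,d\mu\leq w\|p\|_2\|\dot y\|_2+\epsilon ET\qquad\textrm{holds}.$$
\end{corollary}
\begin{proof}
The length of the curve is at most $\sqrt{TA}=O(E^\theta)$. Set $\lambda:=\log(1/E)$, and apply Theorem~\ref{thm:virial} with $r:=E^w/\lambda$ and $\tau:=4\theta\lambda$. Then $\Lambda=w\lambda+\log\lambda$. The last two terms in the theorem are $O(ET)$, since $e^{-\tau/2}P=O(E^{1/2+2\theta})$.

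On the other hand, we have $\Phi(f)=\lambda f+E\,\Phi(f/E)$, and $\Phi$ is bounded below on $(-\infty,M]$. The left side in the theorem is therefore at least $\lambda\int f(y)\,d\mu-O(ET)$. Dividing by $\lambda$, we obtain
$$\int f(y)\,d\mu\leq w\|p\|_2\|\dot y\|_2+\big(4CM\theta+o(1)\big)ET\qquad\textrm{as }E\to0.$$
Any $\theta<\epsilon/(4CM)$ will do.
\end{proof}

We close the section with an elementary way to turn decrease over time windows into a rate.

\begin{lemma}[Decay]\label{lem:decay}
Let $W$ be a nonnegative, nonincreasing function of a large real or integer variable. Fix $\gamma>2$ and $\theta,\epsilon\in(0,\frac12)$. Suppose that the inequality
\begin{equation}\label{eqn:window}
W(t+T)\leq(1-\gamma T/t)\,W(t)
\end{equation}
holds for all large $t$ satisfying $W(t)>0$ and $T:=\lceil W(t)^{\theta-1/2}\rceil\leq\epsilon t$. Then $W(t)=O(t^{-2-2\delta})$ for some $\delta>0$.
\end{lemma}
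\begin{proof}
Set $b:=\min\{\gamma,2/(1-2\theta)\}>2$. Starting from a large $t_0$, put $t_{j+1}:=t_j+T$ when the two conditions hold at $t_j$, and $t_{j+1}:=t_j+1$ otherwise. In the first case $t_j^bW(t_j)$ does not increase, since $1-\gamma u\leq(1+u)^{-b}$ for $u\geq0$. In the second case $W(t_j)=O(t_j^{-2/(1-2\theta)})$, so $t_{j+1}^bW(t_{j+1})$ is below a fixed constant. Thus $t_j^bW(t_j)$ is bounded. Since $t_{j+1}\leq2t_j$ and $W$ is monotone, the result follows.
\end{proof}

\section{Illustration: inertial dynamics with vanishing damping}\label{sec:ode}
The continuous model shows the argument in its simplest form. By a solution of \eqref{eqn:ode} we mean a curve on $[1,\infty)$ with a locally absolutely continuous derivative that satisfies the inclusion almost everywhere.

\begin{theorem}[Convergence of the accelerated flow]\label{thm:ode}
Let $f\colon\R^n\to\R$ be locally Lipschitz and subanalytic. Suppose either that $\alpha>3$, or that $\alpha>2$ and $f$ has a locally Lipschitz gradient. Then every bounded solution of \eqref{eqn:ode} converges to a stationary point $x^*$, and for some $\delta>0$ it satisfies
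\begin{enumerate}
\item {\bf(finite length)} $\quad\int_t^\infty\|\dot x\|=O(t^{-\delta})$,
\item {\bf(accelerated rate)} $\quad f(x(t))-f(x^*)+\frac12\|\dot x(t)\|^2=O(t^{-2-2\delta})$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $U$ be a ball containing the solution, and set $g:=-\ddot x-\frac\alpha t\dot x$. By \eqref{eqn:chain}, the energy $W:=f(x)+\frac12\|\dot x\|^2$ satisfies $\dot W=-\frac\alpha t\|\dot x\|^2$. It is bounded below, so after subtracting a constant from $f$ we may assume that it decreases to zero.

Set $w:=1$ under the first hypothesis and $w:=1/2$ under the second. In either case we may fix $\gamma$ with $2<\gamma<\alpha/(w+\frac12)$. We will verify \eqref{eqn:window} for small $\epsilon$ and a suitable $\theta$. The constants in terms written $O(\epsilon)$ depend only on $\alpha$.

Suppose that \eqref{eqn:window} fails at a large time $t$, and set $E:=W(t)$. Then $W\geq(1-\gamma\epsilon)E$ on $[t,t+T]$, and
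\begin{equation}\label{eqn:S}
S:=\int_t^{t+T}\|\dot x\|^2\leq(1+\epsilon)\frac\gamma\alpha ET.
\end{equation}
Choose times $t_1\in[t,t+\epsilon T]$ and $t_2\in[t+(1-2\epsilon)T,t+(1-\epsilon)T]$ at which $\|\dot x\|^2\leq S/(\epsilon T)$. On $[t_1,t_2]$, define a trajectory by
$$y:=x,\qquad p(u):=(u/t)^\alpha\dot x(u),\qquad d\mu:=(u/t)^\alpha\,du.$$
The weight $(u/t)^\alpha$ equals $1+O(\epsilon)$. We have $f(x)\leq E$ and $|f(x)|\leq E+\frac12\|\dot x\|^2$. The duration, energy, and endpoint conditions of Corollary~\ref{cor:equi} therefore hold with a constant $M$ independent of $t$ and $\theta$.

The force condition is immediate when $w=1$, since $g$ is bounded. When $w=1/2$, integrate the differential equation over $[u,u+1]$ and use Lipschitz continuity of the gradient to obtain
$$\|g(u)\|\leq\|\dot x(u)\|+\|\dot x(u+1)\|+C\int_u^{u+1}\|\dot x\|.$$
Since $\epsilon T\geq1$ for large $t$, this gives $\int\|g\|\,d\mu=O(\sqrt{TS})=O(\sqrt E\,T)$, as required.

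Now fix $\theta$ as in Corollary~\ref{cor:equi}. For large $t$ we deduce $\int_{t_1}^{t_2}f(x)\leq wS+O(\epsilon)ET$, and hence
$$(1-O(\epsilon))ET\leq\int_{t_1}^{t_2}W\leq\big(w+\tfrac12\big)S+O(\epsilon)ET.$$
For small $\epsilon$, this contradicts \eqref{eqn:S} and the choice of $\gamma$. Lemma~\ref{lem:decay} thus yields $W(t)=O(t^{-2-2\delta})$.

By the Cauchy-Schwarz inequality, we have $\int_t^{2t}\|\dot x\|\leq t\sqrt{2W(t)/\alpha}=O(t^{-\delta})$. Summing over dyadic intervals proves the length estimate, so $x(t)$ has a limit $x^*$. Then $\|\dot x\|^2=2(W-f(x))$ converges, and its limit must be zero. Hence $f(x^*)=0$, which gives the rate. Finally, the differential equation shows $\int_t^{t+1}g\to0$. Since $\partial f$ is upper semicontinuous with convex values, we conclude $0\in\partial f(x^*)$.
\end{proof}

\begin{remark}[The thresholds]
Neither threshold can be lowered, even for convex functions of one variable. For $f(x)=x^2/2$, the Bessel solution $t^{-\nu}J_\nu(t)$ with $\nu=(\alpha-1)/2$ oscillates with amplitude of order $t^{-\alpha/2}$. Both estimates therefore fail when $\alpha\leq2$. For $f(x)=|x|$ and $\alpha<3$, the rate $t^{-2\alpha/3}$ is known to be optimal \cite{aad}.
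\end{remark}

\section{Discrete extension: Nesterov's method}\label{sec:nag}
We now return to the iteration \eqref{eqn:nag}. Fix a subanalytic $C^5$ function $f\colon\R^n\to\R$, a closed ball $U$, and a Lipschitz constant $L>0$ for $\nabla f$ on $U$. Fix also coefficients $\beta_k\in[0,1]$ satisfying
$$k(1-\beta_k)\to\alpha>3/2.$$
This covers Nesterov's original sequence and the common choice $\beta_k=(k-1)/(k+2)$.

\begin{theorem}[Convergence of Nesterov's method]\label{thm:nag}
There exists $\bar s>0$ with the following property. Let $0<s\leq1/L$, and suppose that the points $x_k$ and $y_k$ generated by \eqref{eqn:nag} lie in $U$. Assume either that $\|x_{k+1}-x_k\|\to0$ or that $s\leq\bar s$. Then $x_k$ converges to a stationary point $x^*$, and for some $\delta>0$ we have
\begin{enumerate}
\item {\bf(finite length)} $\quad\sum_{j\geq k}\|x_{j+1}-x_j\|=O(k^{-\delta})$,
\item {\bf(accelerated rate)} $\quad f(x_k)\leq f(x^*)+O(k^{-2-2\delta})$,
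\item {\bf(near-stationarity)} $\quad\|\nabla f(y_k)\|=O(k^{-1-\delta})$.
\end{enumerate}
\end{theorem}

Without convexity, the natural discrete energy need not decrease. We first correct it, and then argue as in Section~\ref{sec:ode}. Throughout, set $v_k:=x_k-x_{k-1}$ and $g_k:=\nabla f(y_k)$, so that
\begin{equation}\label{eqn:rec}
v_{k+1}=\beta_kv_k-sg_k,\qquad y_{k+1}-y_k=\beta_{k+1}v_{k+1}-sg_k.
\end{equation}

\subsection{A decreasing energy}
Call a real sequence $R_k$ a {\em corrector} if, for some integer $m$, it satisfies
$$R_k=O\big(\widehat G_k^2+\widehat G_k\|v_k\|+\|v_k\|^3+\|v_k\|^2/k^2\big),\qquad\textrm{where }\widehat G_k:=\sum_{|j|\leq m}\|g_{k+j}\|.$$
The constant here may depend on $s$. By \eqref{eqn:rec}, we have $\|v_{k+j}\|=O(\|v_k\|+\widehat G_k)$ for $|j|\leq m$. Hence sums and index shifts of correctors are correctors.

We write $\phi_k\preceq\psi_k$ if $\phi_k\leq\psi_k+R_k-R_{k+1}$ holds for some corrector $R_k$ and all large $k$. We write $\phi_k\simeq\psi_k$ in the case of equality. In particular, any corrector satisfies $R_{k+j}\simeq R_k$ for each fixed $j$.

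\begin{lemma}[Modified energy]\label{lem:energy}
There exists $\epsilon_0>0$, depending only on $f$, $U$, $L$, and $\alpha$, with the following property. Suppose that $s\leq1/L$, that the points $x_k$ and $y_k$ lie in $U$, and that $s\|v_k\|\leq\epsilon_0$ for all large $k$. Then there are a corrector $R_k$ and a constant $c>0$ such that the sequence $W_k:=sf(y_k)+\frac12\|v_k\|^2+R_k$ satisfies
\begin{equation}\label{eqn:energy}
W_{k+1}\leq W_k-\frac{\alpha-o(1)}{k}\|v_k\|^2-c\big(s^2\|g_k\|^2+\|v_k\|^4\big)\qquad\textrm{for all large }k.
\end{equation}
\end{lemma}
\begin{proof}
In this proof, the constants $c$ and $C$, and those in the displayed $O(\cdot)$ terms, do not depend on $s$. Define
$$V_k:=\sum_{|j|\leq2}\|v_{k+j}\|,\qquad G_k:=\sum_{|j|\leq1}\|g_{k+j}\|,\qquad Q_k:=s^2G_k^2+V_k^4,$$
$$a_k:=y_{k+1}-2y_k+y_{k-1},\qquad b_k:=\tfrac12(y_{k+1}-y_{k-1}),\qquad h_k:=g_k+g_{k-1}.$$
The sequences $V_k$ and $G_k$ are bounded. From \eqref{eqn:rec} we obtain $sG_k\leq2V_k$, along with
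\begin{equation}\label{eqn:ab}
a_k=-s(2g_k-g_{k-1})+O(V_k/k),\qquad2b_k=v_{k+1}+\beta_kv_k-sh_k+O(V_k/k).
\end{equation}

\smallskip\noindent{\em Step 1: energy balance.} Simpson's rule on the segment from $y_{k-1}$ to $y_{k+1}$ gives
$$f(y_{k+1})-f(y_{k-1})=\tfrac13\big\langle g_{k-1}+4\nabla f(y_k+\tfrac12a_k)+g_{k+1},\,b_k\big\rangle+O(V_k^5).$$
Taylor expansions at $y_k$ give
\begin{align*}
\nabla f(y_k+\tfrac12a_k)&=g_k+\tfrac12\nabla^2f(y_k)a_k+O(\|a_k\|^2),\\
2\nabla^2f(y_k)b_k&=g_{k+1}-g_{k-1}+O(\|a_k\|V_k+V_k^3).
\end{align*}
Hence, up to an error $O(\|a_k\|^2V_k+V_k^5)$, the difference $f(y_{k+1})-f(y_{k-1})$ equals
$$2\langle g_k,b_k\rangle+\tfrac13\langle g_{k+1}-2g_k+g_{k-1},b_k\rangle+\tfrac13\langle g_{k+1}-g_{k-1},a_k\rangle.$$
Shifting indices and using $b_{k+1}-b_k=\frac12(a_k+a_{k+1})$, we find
$$\langle g_{k+1}-2g_k+g_{k-1},b_k\rangle\simeq-\tfrac12\langle g_{k+1}-g_k,a_k+a_{k+1}\rangle\simeq-\tfrac12\langle g_{k+1}-g_{k-1},a_k\rangle.$$
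Next, \eqref{eqn:rec} and \eqref{eqn:ab} yield
\begin{align*}
\langle g_{k+1}-g_{k-1},a_k\rangle&\simeq-\tfrac s2\|g_{k+1}-g_{k-1}\|^2+O(G_kV_k/k),\\
2s\langle g_k,b_k\rangle&\simeq\beta_k^2\|v_k\|^2-\|v_{k+1}\|^2-\tfrac{s^2}2\|h_k\|^2+O(sG_kV_k/k).
\end{align*}
Setting $H_k:=\frac s2(f(y_k)+f(y_{k-1}))+\frac12\|v_k\|^2$, we conclude
\begin{equation}\label{eqn:balance}
H_{k+1}-H_k\preceq-\frac{1-\beta_k^2}2\|v_k\|^2-\frac{s^2}4\|h_k\|^2+C\Big(sV_kQ_k+\frac{\sqrt{Q_k}\,V_k}k+\frac{V_k^2}{k^2}\Big).
\end{equation}

\smallskip\noindent{\em Step 2: the dissipation controls the errors.} We claim
\begin{equation}\label{eqn:coercive}
Q_k\preceq C\big(s^2\|h_k\|^2+V_k^2/k^2\big).
\end{equation}
First, observe
$$4g_k=h_{k+1}+h_k-(g_{k+1}-2g_k+g_{k-1})=h_{k+1}+h_k-\nabla^2f(y_k)a_k+O(V_k^2).$$
Since $sL\leq1$ and $2g_k-g_{k-1}=3g_k-h_k$, the first equation in \eqref{eqn:ab} gives
$$\|g_k\|\leq\|h_{k+1}\|+2\|h_k\|+O(V_k^2+V_k/k).$$
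Squaring and shifting indices, we deduce
\begin{equation}\label{eqn:G}
s^2G_k^2\preceq C\big(s^2\|h_k\|^2+V_k^4+V_k^2/k^2\big).
\end{equation}

Second, we use the fact that a bounded sequence cannot keep its speed without turning. Set $z_k:=x_{k+1}+x_k$ and $u_k:=z_k-z_{k-1}=v_{k+1}+v_k$. The sequence $\Psi_k:=\|u_k\|^2\langle u_k,z_k\rangle$ is a corrector, and it satisfies
$$\Psi_k-\Psi_{k-1}=\|u_k\|^4+\big\langle\|u_k\|^2u_k-\|u_{k-1}\|^2u_{k-1},\,z_{k-1}\big\rangle.$$
Since $u_k-u_{k-1}=-sh_k+O(V_k/k)$, we obtain
$$\|u_k\|^4\preceq CV_k^2\big(s\|h_k\|+V_k/k\big).$$
We also have $V_k^4\preceq C\|v_k\|^4$ and $2v_k=u_k+sg_k+O(V_k/k)$. Young's inequality therefore gives
\begin{equation}\label{eqn:V}
V_k^4\preceq C\big(s^2\|h_k\|^2+V_k^2/k^2+s^4G_k^4\big).
\end{equation}
Now $s^2G_k^2\leq CsV_k$, and hence $s^4G_k^4\leq C\epsilon_0Q_k$ for large $k$. If $\epsilon_0$ is small, then \eqref{eqn:G} and \eqref{eqn:V} imply \eqref{eqn:coercive}.

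\smallskip\noindent{\em Step 3: conclusion.} Insert \eqref{eqn:coercive} into \eqref{eqn:balance}. Decreasing $\epsilon_0$ if necessary and using Young's inequality, we obtain
$$H_{k+1}-H_k\preceq-\frac{1-\beta_k^2}2\|v_k\|^2-cQ_k+\frac{CV_k^2}{k^2}.$$
The last term is $\preceq C\|v_k\|^2/k^2$, and $\frac12(1-\beta_k^2)=(\alpha+o(1))/k$. Finally, the trapezoid rule shows that $f(y_k)-f(y_{k-1})=O(G_kV_k+V_k^3)$ is a corrector. The result follows.
\end{proof}

\subsection{Convergence of the iterates}
\begin{proof}[Proof of Theorem~\ref{thm:nag}]
Set $\bar s:=\epsilon_0/\operatorname{diam}U$. Lemma~\ref{lem:energy} then applies under either hypothesis. The sequence $W_k$ is bounded and eventually nonincreasing. Replacing $f$ by $sf$ plus a constant, we may assume that $s=1$ and $W_k$ decreases to zero. Summing \eqref{eqn:energy} shows $v_k\to0$, together with
\begin{equation}\label{eqn:gsum}
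\sum_{j\geq k}\|g_j\|^2=O(W_k).
\end{equation}
By the definition of a corrector, for each $\epsilon>0$ there is a constant $C_\epsilon$ satisfying
\begin{equation}\label{eqn:approx}
\big|W_j-f(y_j)-\tfrac12\|v_j\|^2\big|\leq\epsilon\|v_j\|^2+C_\epsilon\widehat G_j^2\qquad\textrm{for all large }j.
\end{equation}

Fix $\gamma$ with $2<\gamma<4\alpha/3$. We again verify \eqref{eqn:window}, for small $\epsilon$ and a suitable $\theta\leq\epsilon$. The constants in terms written $O(\epsilon)$ depend only on $\alpha$. Suppose that \eqref{eqn:window} fails at a large index $k$, and set $E:=W_k$. Then $W_j\geq(1-\gamma\epsilon)E$ for $k\leq j\leq k+T$, and \eqref{eqn:energy} gives
\begin{equation}\label{eqn:S2}
S:=\sum_{j=k}^{k+T-1}\|v_j\|^2\leq\Big(\frac\gamma\alpha+O(\epsilon)\Big)ET.
\end{equation}
Note that $T\to\infty$ as $k\to\infty$. Choose indices $i\in[k+\epsilon T,k+2\epsilon T]$ and $i'\in[k+(1-2\epsilon)T,k+(1-\epsilon)T]$ for which $\|v_{i+1}\|^2$ and $\|v_{i'+1}\|^2$ are at most $2S/(\epsilon T)$.

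We define a trajectory on $[i,i']$ as follows. Let $y(\cdot)$ be the piecewise affine curve with $y(j)=y_j$. Set $\pi_j:=\prod_{l=i+1}^j\beta_l^{-1}$, which equals $1+O(\epsilon)$ for $i\leq j\leq i'$. Let $\mu$ have mass $\pi_j$ at each integer $j\in(i,i']$, and put
$$p(t):=\pi_jv_{j+1}\qquad\textrm{for }t\in[j,j+1).$$
By \eqref{eqn:rec}, the jump of $p$ at $j$ is exactly $-\pi_jg_j$, as required. From \eqref{eqn:rec} and \eqref{eqn:gsum}, we obtain
$$\|p\|_2\leq(1+O(\epsilon))\sqrt S,\qquad\|\dot y\|_2\leq\sqrt S+O(\sqrt E),\qquad\int\|g\|\,d\mu=O(\sqrt{ET}).$$
Since $T\geq E^{\theta-1/2}$, we have $\sqrt{ET}\leq E^{3/4-\theta/2}T$. Thus the force condition of Corollary~\ref{cor:equi} holds with $w:=\frac14+\epsilon$. The energy condition follows from \eqref{eqn:gsum}, \eqref{eqn:approx}, and \eqref{eqn:S2}. The duration and endpoint conditions hold by construction. In all cases, $M$ is independent of $k$ and $\theta$.

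Fix $\theta\leq\epsilon$ as in Corollary~\ref{cor:equi}. For large $k$ we deduce
$$\sum_{j=i+1}^{i'}f(y_j)\leq\tfrac14S+O(\epsilon)ET.$$
By \eqref{eqn:gsum}, the terms $C_\epsilon\widehat G_j^2$ sum to $O(E)=o(ET)$ over these indices. Summing \eqref{eqn:approx} therefore yields
$$(1-O(\epsilon))ET\leq\sum_{j=i+1}^{i'}W_j\leq\tfrac34S+O(\epsilon)ET.$$
For small $\epsilon$, this contradicts \eqref{eqn:S2} and the choice of $\gamma$. Lemma~\ref{lem:decay} gives $W_k=O(k^{-2-2\delta})$.

Near-stationarity now follows from \eqref{eqn:gsum}. By \eqref{eqn:energy} and the Cauchy-Schwarz inequality, we have $\sum_{j=k}^{2k}\|v_j\|=O(k\sqrt{W_k})=O(k^{-\delta})$, and summing over dyadic ranges proves the length estimate. Hence $x_k$ and $y_k$ converge to a point $x^*$ with $\nabla f(x^*)=0$. Passing to the limit in \eqref{eqn:approx} shows $f(x^*)=0$. Finally, a gradient step with learning rate at most $1/L$ does not increase $f$, so \eqref{eqn:gsum} and \eqref{eqn:approx} give
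$$f(x_{k+1})\leq f(y_k)\leq W_k+O(\widehat G_k^2)=O(k^{-2-2\delta}).$$
The proof is complete.
\end{proof}

\subsection*{Conclusion}
For methods without momentum, vanishing step-sizes make limit points stationary, and the {\L}ojasiewicz inequality makes the iterates converge. We have shown that for Nesterov's method on smooth subanalytic functions, the same hypothesis on the step-sizes yields both convergence and an accelerated rate. Two questions remain. We do not know whether boundedness alone forces the step-sizes to vanish at the learning rate $s=1/L$. We have also not treated accelerated proximal gradient or prox-linear methods on nonsmooth problems. The results of Section~\ref{sec:main} require no smoothness, but Lemma~\ref{lem:energy} does, and a nonsmooth replacement for it is the natural next step.

\end{document}
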